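\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rek}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Subconvexity for all standard $L$-functions]{Subconvexity for all standard $L$-functions over $\Q$, and power-saving correlation and decorrelation for newforms}
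\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge1$, we prove that there exists $\delta_n>0$ such that
\[
L(1/2,\pi)\ll_n \CC(\pi)^{1/4-\delta_n}
\]
for all unitary cuspidal automorphic representations $\pi$ of $\GL_n(\A_\Q)$, where $\CC(\pi)$ is the analytic conductor. The bound is uniform in all aspects. It needs no hypothesis on the ramification of $\pi$, and it does not assume the Ramanujan conjecture. As an application, we obtain holomorphic quantum unique ergodicity and decorrelation, at the rate $(kq)^{-\delta}$, for newforms of any even weight $k$ and any level $q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y_0(q)=\Gamma_0(q)\backslash\mathbb{H}$, with the measure $d\mu=y^{-2}dxdy$. Let $f$ and $g$ be holomorphic newforms of even weight $k$, level $q$, and trivial nebentypus. Let $F_k$ and $G_k$ be multiples of $y^{k/2}f$ and $y^{k/2}g$ with $L^2$-norm one on $Y_0(q)$. For a test function $\varphi$ on $Y_0(1)$, put
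\[
\mathscr{D}(\varphi;f,g)=\int_{Y_0(q)}\varphi F_k\overline{G_k}\,d\mu-\mathbf{1}_{f=g}\frac{3}{\pi}\int_{Y_0(1)}\varphi\,d\mu .
\]
That this tends to zero as $kq\to\infty$ is holomorphic quantum unique ergodicity (QUE) when $f=g$, and decorrelation when $f\ne g$.

Holowinsky and Soundararajan \cite{HS} proved QUE for $q=1$, and Nelson, Pitale, and Saha \cite{NPS} proved it for all levels. Lester, Matom\"aki, and Radziwi\l\l\ \cite{LMR} made the dependence on $\varphi$ explicit for $q=1$. Huang \cite{Hu1} proved decorrelation for $q=1$. Wattanawanichkul \cite{W} obtained the rate $(\log kq)^{-0.0358\ldots}$ in both problems, with $q$ squarefree when $f\ne g$. Logarithmic rates have recently been found for Hecke--Maa{\ss} forms as well \cite{Hu2,Z}. Here we save a power of $kq$.

\begin{thm}\label{thm:que}
There exist absolute constants $A,\delta>0$ with the following property. Let $f$ and $g$ be as above, with $q$ arbitrary. Let $M\ge1$, and let $\varphi\in C_c^\infty(Y_0(1))$ satisfy $y^{a+b}\partial_x^a\partial_y^b\varphi\ll_{a,b}M^{a+b}$ for all $a,b\ge0$. Then
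\[
\mathscr{D}(\varphi;f,g)\ll M^A(kq)^{-\delta}.
\]
\end{thm}

The earlier rates are logarithmic because the bounds available for the relevant $L$-functions save only logarithms. Let $\mathfrak{F}_n$ be the set of unitary cuspidal automorphic representations of $\GL_n(\A_\Q)$. We do not normalize central characters, so $\mathfrak{F}_n$ is stable under twisting by $|\det|^{it}$. The convexity bound is $L(1/2,\pi)\ll\CC(\pi)^{1/4+\varepsilon}$. Soundararajan \cite{S} obtained $\CC(\pi)^{1/4}(\log\CC(\pi))^{\varepsilon-1}$ under a weak form of the Ramanujan conjecture, and \cite{W} refines this for Rankin--Selberg $L$-functions. Soundararajan and Thorner \cite{ST} saved a small power of $\log\CC(\pi)$ unconditionally.

The subconvexity problem asks for a power saving. It is classical for $n=1$ (see \cite{HB}), and Michel and Venkatesh \cite{MV} solved it for $n=2$. For $n\ge3$, the known results restrict the local components of $\pi$. They include twists of a fixed form on $\GL_3$ \cite{Mun}, archimedean parameters of uniform growth \cite{BB,Nel}, and a $p$-adic analogue of that condition \cite{HN}. There are also results for Rankin--Selberg products whose conductor does not drop too far \cite{HMN,HY}, and for certain symmetric squares \cite{Mit}. These results do not cover forms of prime conductor on $\GL_3$, or the adjoint lifts that govern QUE. Our main theorem removes all such restrictions.

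\begin{thm}\label{thm:main}
For every $n\ge1$, there exists $\delta_n>0$ such that if $\pi\in\mathfrak{F}_n$, then
\[
L(1/2,\pi)\ll_n\CC(\pi)^{1/4-\delta_n}.
\]
\end{thm}

The bound extends to isobaric sums by multiplicativity. The known cases of functoriality \cite{GeJ,Ram,KS,NT} therefore give the following.

\begin{cor}
Let $\pi_1\in\mathfrak{F}_2$ and $\pi_2\in\mathfrak{F}_2\cup\mathfrak{F}_3$. Let $f$ be a holomorphic newform of weight at least $2$, and fix $n$. Each of
\[
L(\tfrac12+it,\pi_1\times\pi_2),\qquad L(\tfrac12+it,\ad\pi_1),\qquad L(\tfrac12+it,\mathrm{Sym}^nf)
\]
satisfies a subconvex bound in terms of its analytic conductor, uniformly in $t$, $\pi_1$, $\pi_2$, and $f$.
\end{cor}

\begin{rek}
The exponent $\delta_n$ is very small, and we have not tried to optimize it. Our proof does not cover Rankin--Selberg products that are not known to be automorphic.
\end{rek}

\section{Outline of the paper}

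Let $Q=\CC(\pi)$ and $X=Q^{1/2}$. We need cancellation in $\sum_{k\asymp X}\lambda_\pi(k)/k$. Take $r$ very large in terms of $n$, and put $m=7r/5$. The $m$-th power of our sum is the inner product of two Hecke polynomials on $\GL_r$. One is a piece of $L(s,\pi\times\sigma)$ of length $X^m$. The other is the $m$-th power of a piece of $L(s,\sigma)$ of length $X$. We compute this inner product as an average over about $c^r$ cusp forms $\sigma$ whose conductor is essentially a prime $c\asymp Q^{5/7}$.

The functional equations shorten both polynomials from $c^{0.98r}$ to about $c^{0.42r}$, and they introduce a high power of the root number of $\sigma$. That factor changes in a simple way when $\sigma$ is twisted by a character of small conductor. So the Cauchy--Schwarz inequality over such twists removes it. What remains is a correlation of two polynomials of length about $c^{0.84r}$, which is less than the size of the family.

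The difficulty is that Hecke eigenvalues in such a family stop being orthogonal beyond length $c$, as Iwaniec and Li \cite{IL} found for $r=2$. The failure comes from lattices that have a very short vector. Three propositions control these lattices.

Sections \ref{sec:L} and \ref{sec:back} contain background. In Section \ref{sec:proof}, we state the three propositions and deduce Theorem \ref{thm:main}. We prove them in Sections \ref{sec:H}, \ref{sec:O}, and \ref{sec:A}. In Section \ref{sec:que}, we prove Theorem \ref{thm:que}.

Several tools come from earlier work. Munshi \cite{Mun} used a family of automorphic forms as a delta symbol. Differencing with a small auxiliary modulus goes back to Heath-Brown \cite{HB}. Our test vectors at the auxiliary prime are microlocalized in the sense of \cite{NV,HN}. The function $H$ in Section \ref{sec:H} is a height function of the kind used in \cite{EMM}. The integrals in Section \ref{subsec:CT} are those of \cite{JPS}, and the passage from QUE to decorrelation is the amplification argument of \cite{MV}.

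\section{Properties of \texorpdfstring{$L$}{L}-functions}\label{sec:L}

Until Section \ref{sec:que}, we fix $n\ge2$, and $\pi\in\mathfrak{F}_n$ has large analytic conductor $Q$. The integer $r$ is a multiple of $200$, sufficiently large in terms of $n$. Implied constants may depend on $n$, $r$, and $\varepsilon$. The constants $B$ and $B_0$ depend only on $n$, and $B$ may increase from line to line. We write $x\lesssim y$ for $x\ll Q^\varepsilon y$. A quantity is \emph{negligible} if it is $O_A(Q^{-A})$ for all $A$. A \emph{weight} is a smooth function, supported in a fixed compact subset of $(0,\infty)$, each of whose derivatives is $\lesssim1$. The letter $\ell$ denotes a prime, and $\psi$ is the standard character of $\A/\Q$.

\subsection{Standard and Rankin--Selberg \texorpdfstring{$L$}{L}-functions}

Let $\rho$ be an isobaric sum of unitary cuspidal representations, of total rank $s\le r$. Write $N_\rho$ for its arithmetic conductor. Write $\alpha_\rho(\ell)$ for the $s$ inverse roots of its Euler factor at $\ell$, some of which may be zero. By \cite{LRS,MS},
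\begin{equation}\label{eq:LRS}
|\alpha_{\rho,i}(\ell)|\le\ell^{1/2-1/(s^2+1)},
\end{equation}
and the analogous bound holds at infinity. We put $\vartheta=1/(n^2+1)$.

The function $L(z,\pi\times\rho)$ has the usual functional equation \cite{JPS}, and $\CC(\pi\times\rho)\ll Q^s\CC(\rho)^n$ by \cite{BH}. A pole at $1+it$ requires a constituent $\widetilde\pi|\det|^{-it}$ of $\rho$, and hence $Q\ll\CC(\rho)(1+|t|)^n$. If $\CC(\rho)\le Q^{4/5}$, poles therefore contribute negligibly when we shift contours against the Mellin transform of a weight.

Define the naive product
\[
L^\circ(z,\pi\times\rho)=\prod_\ell\prod_{i,i'}(1-\alpha_{\pi,i}(\ell)\alpha_{\rho,i'}(\ell)\ell^{-z})^{-1}.
\]
In the Weil--Deligne parameter of $\rho_\ell$, the indecomposable summands other than unramified characters have total dimension at most $2v_\ell(N_\rho)$. Hence
\begin{equation}\label{eq:naive}
L^\circ(z,\pi\times\rho)=L(z,\pi\times\rho)\prod_{\ell\mid N_\rho}\mathcal{Q}_\ell(\ell^{-z}),\qquad\deg\mathcal{Q}_\ell\le2n\,v_\ell(N_\rho),
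\end{equation}
where the polynomial $\mathcal{Q}_\ell$ has inverse roots of modulus at most $\ell$. By Li \cite[Theorem 2]{Li} and \eqref{eq:LRS}, for all $\varepsilon,\varepsilon'>0$,
\begin{equation}\label{eq:Li}
L^\circ(1+\varepsilon,\rho\times\widetilde\rho)\ll_{\varepsilon,\varepsilon'}\CC(\rho)^{\varepsilon'}.
\end{equation}
By the Cauchy--Schwarz inequality, this also gives the convexity bound for $L(z,\pi\times\rho)$.

\subsection{Two local lemmas}

Let $\e_1,\dots,\e_s$ be the standard row vectors, and let $K_\ell=\GL_s(\Z_\ell)$. For $b\ge0$, let $\mathcal{M}(b)$ be the set of nonsingular $a\in M_s(\Z_\ell)$ with $\e_sa\equiv\e_s\pmod{\ell^b}$. Put $K_1(\ell^b)=\mathcal{M}(b)\cap K_\ell$.

\begin{lem}\label{lem:GJ}
If $\rho_\ell$ has conductor $\ell^{\mathfrak f}$, then the operator-valued power series
\[
\prod_i(1-\alpha_{\rho,i}(\ell)x)\int_{\mathcal{M}(b)}(x\ell^{-(s-1)/2})^{v_\ell(\det a)}\widetilde\rho_\ell(a^{-1})\,da
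\]
is a polynomial in $x$ of degree at most $b-\mathfrak f$.
\end{lem}
\begin{proof}
This is a Godement--Jacquet integral divided by its $L$-factor, so it is a polynomial \cite{GoJ}. The Fourier transform of $\mathbf{1}_{\mathcal{M}(b)}$ is supported on $v_\ell(\det)\ge-b$. So the dual integral, divided by its $L$-factor, contains no power of $x$ above $x^b$. The $\epsilon$-factor is a multiple of $x^{\mathfrak f}$, and the local functional equation gives the result.
\end{proof}

\begin{lem}\label{lem:Cap}
The center of $U(\mathfrak{gl}_s)$ contains elements $\Omega_0,\dots,\Omega_s$ whose eigenvalues satisfy $\sum_w|\Omega_w(\rho_\infty)|\asymp\CC(\rho_\infty)$. Each is a combination of monomials in the $E_{ii'}$ having at most one factor with $i=s$.
\end{lem}
\begin{proof}
Take the Capelli determinant with parameter $w$ (see \cite{HU}). It acts by $\prod_i(w+\nu_i)$, where $(\nu_i)$ is the infinitesimal character. Moreover, $\CC(\rho_\infty)\asymp\prod_i(1+|\nu_i|)$.
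\end{proof}

\section{Background on lattices and Poincar\'e series}\label{sec:back}

Let $G_s=\GL_s$ act on row vectors. Let $P_s$ be the stabilizer of $\e_s$, with left Haar measure, and let $U_s$ be the upper triangular unipotent group. We write $[G_s]=G_s(\Q)\backslash G_s(\A)$, and similarly for other groups.

\subsection{Lattices}

To $g\in G_s(\A)$ we attach the lattice
\[
\Lambda(g)=\{w\in\Q^s:wg_\ell\in\Z_\ell^s\text{ for all }\ell\},\qquad|w|=\|wg_\infty\|.
\]
Its covolume is $|\det g|_\A$. Let $\mu_1\le\dots\le\mu_s$ be its successive minima, and let $\theta_C(\Lambda)$ count the $w\in\Lambda$ with $|w|\le1/C$. The geometry of numbers gives
\begin{equation}\label{eq:theta}
\theta_C(\Lambda)\asymp\prod_i\max\Big(1,\frac1{C\mu_i}\Big)\asymp\frac{\#\{y\in\Lambda^*:|y|\le C\}}{C^s\covol\Lambda}.
\end{equation}
For a rational subspace $V$, we write $\Lambda/V$ for the image of $\Lambda$ in $\Q^s/V$, with the quotient norm. Suppose that $V$ is spanned by vectors realizing the first $i$ minima. Then $\Lambda\cap V$ has a basis of length $\ll\mu_i$, and $\mu_1(\Lambda/V)\gg\mu_{i+1}$. Linear forms $y$ are column vectors, so $yw$ is the map $v\mapsto y(v)w$.

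\subsection{Whittaker and Poincar\'e series}

Fix a generic character $\psi$ of $[U_s]$. A \emph{datum} is a smooth function $W$ on $G_s(\A)$, or on $P_s(\A)$, that transforms on the left by $(U_s(\A),\psi)$ and has compact support modulo $U_s(\A)$. Define
\[
f_W(g)=\sum_{\gamma\in U_s(\Q)\backslash P_s(\Q)}W(\gamma g),\qquad F_W(g)=\sum_{\gamma\in P_s(\Q)\backslash G_s(\Q)}f_W(\gamma g).
\]
The terms of the second sum are indexed by the vectors $\xi=\e_s\gamma$. The map $W\mapsto f_W$ extends to an isometry onto the cuspidal part of $L^2(P_s(\Q)\backslash G_s(\A))$, and likewise for $[P_s]$.

On the support of each datum that we use, the Iwasawa torus coordinates satisfy $|t_i|_\A\ll1$ and $|\det t|_\A\asymp1/N$, for some \emph{length} $N\le Q^{O(1)}$. So $\theta_1\ll N$ on the support, and the series above have $Q^{O(1)}$ nonzero terms. If $W_\infty$ lies in a bounded set of test functions, then their archimedean derivatives of every order are bounded by one fixed power of $Q$.

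\subsection{Hecke operators}

On right $K_1(\ell^b)$-invariant functions, define
\[
T_{\ell^i}F(g)=\ell^{-i(s-1)/2}\sum_{\substack{a\in K_1(\ell^b)\backslash\mathcal{M}(b)\\v_\ell(\det a)=i}}F(ga^{-1}),
\]
and extend multiplicatively. If $b=0$, this is a sum over the sublattices of index $\ell^i$. For functions on $P_s$, we sum only over the sublattices that contain $\e_s$. For $b\ge1$, the two definitions agree on functions supported on $P_sK_1(\ell^b)$. Let $S_k$ be the Dirichlet inverse of $T_k$.

For a partition $\kappa$, let $W_\kappa$ be the normalized spherical datum at $\ell$ that is supported on the double coset of $\diag(\ell^{\kappa_i})$. We call $W_\emptyset$ the \emph{basic function}. By Shintani's formula \cite{Sh}, the map from $W_\kappa$ to the Schur polynomial $s_\kappa$ turns $T_{\ell^i}$ and $(-1)^iS_{\ell^i}$ into multiplication by the complete and the elementary symmetric polynomials. There are $s$ variables on $G_s$, and $s-1$ on $P_s$. Globally, let $\kappa=(\kappa_\ell)$, and let $|\kappa|$ be the product of the $\ell^{\sum_i\kappa_{\ell,i}}$. Pieri's rule, the divisor bound, and the Cauchy--Schwarz inequality give
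\begin{equation}\label{eq:Pieri}
\Big\|\sum_ka(k)T_k\sum_\kappa W_\kappa\otimes w_\kappa\Big\|^2\ll\sum_kk^\varepsilon|a(k)|^2\sum_\kappa|\kappa|^\varepsilon\|w_\kappa\|^2,
\end{equation}
and the same holds with $S_k$. Here $w_\kappa$ is the component at the remaining places.

Define $\Pi_k$ and, for a weight $\omega$, the operator $\Pi(N)$ by
\[
\sum_k\frac{\Pi_k}{k^z}=\prod_\ell\prod_{i=1}^n\sum_{a\ge0}\Big(\frac{\alpha_{\pi,i}(\ell)}{\ell^z}\Big)^aT_{\ell^a},\qquad\Pi(N)=\sum_k\frac{\omega(k/N)}{\sqrt k}\Pi_k.
\]
We always use this with $s>n$. By Cauchy's identity, the factor at $\ell$ sends the basic function to
\begin{equation}\label{eq:Wx}
W_x=\sum_\kappa s_\kappa(x)W_\kappa,\qquad x=\alpha_\pi(\ell)\ell^{-z}.
\end{equation}
Only partitions with at most $n$ parts occur, so $\e_s$ is primitive on the support. By \eqref{eq:Li}, we have $\|\Pi(N)W\|\lesssim\|W\|$ when $W$ is basic at the primes involved.

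\subsection{Constant terms}

For subspaces $V\subset V'$, let $\mathcal{U}(V',V)$ be the group of matrices $1+X$ such that $X$ kills $V'$ and has image in $V$.

\begin{lem}\label{lem:torus}
Let $f$ be a function of $X\in\operatorname{Hom}(\Q^s/V',V)\otimes\mathbb{R}$ that is periodic under $\mathfrak n\operatorname{Hom}(\Lambda/V',\Lambda\cap V)$, for some integer $\mathfrak n\ge1$. Suppose that its derivatives of every order are bounded by a fixed power of $Q$. If $\Lambda\cap V$ has a basis of length at most $Q^{-\varepsilon_0}\mathfrak n^{-1}\mu_1(\Lambda/V')$, with $\varepsilon_0>0$ fixed, then $f$ is constant up to a negligible error.
\end{lem}
\begin{proof}
The period lattice has a basis of length $\ll Q^{-\varepsilon_0}$. So every nonzero frequency is $\gg Q^{\varepsilon_0}$.
\end{proof}

For $f$ on $[P_s]$, let $c_Vf$ be its constant term along $\mathcal{U}_V=\mathcal{U}(V+\Q\e_s,V)\subset P_s$.

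\begin{lem}\label{lem:const}
Let $W$ be a datum of rank $s+u$, with $s,u\ge1$, and let $\dim V=s$. If $\e_{s+u}\in V$, then $c_Vf_W=0$. If $V$ is spanned by $\e_1,\dots,\e_s$, then
\[
c_Vf_W(g)=\sum_{\gamma_1\in U_s(\Q)\backslash G_s(\Q)}\ \sum_{\gamma_2\in U_u(\Q)\backslash P_u(\Q)}\int_{\mathcal{U}_V(\A)}W(v\diag(\gamma_1,\gamma_2)g)\,dv.
\]
\end{lem}
\begin{proof}
For a term $\gamma$ of $f_W$, let $\mathcal{V}_i$ be the span of the last $i$ rows of $\gamma$. Call $i$ a jump if $\mathcal{V}_i\cap V\ne\mathcal{V}_{i-1}\cap V$. Suppose that $i$ is a jump and $i+1$ is not. Choose $w\in V\cap\mathcal{V}_i$ outside $\mathcal{V}_{i-1}$, and a form $y$ that kills $V+\mathcal{V}_i$ but not $\mathcal{V}_{i+1}$. The one-parameter group generated by $yw$ lies in $\mathcal{U}_V\cap\gamma^{-1}U\gamma$, and $\psi$ is nontrivial on it. So the $\mathcal{U}_V(\Q)$-orbit of $\gamma$ contributes zero.

In the remaining terms, all the jumps come last. This means that $\mathcal{V}_u$ is a complement of $V$, and in particular $\e_{s+u}\notin V$. The group $\mathcal{U}_V(\Q)$ acts simply transitively on the complements containing $\e_{s+u}$, and unfolding gives the formula.
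\end{proof}

\subsection{Spectral decomposition}

Give the Whittaker model of $\widetilde\rho_v$ the norm whose square is $\int_{U_{s-1}\backslash G_{s-1}}|\cdot|^2$. This norm is $G_s$-invariant \cite{Ber,Bar}. At finite places where $\rho$ is unramified, rescale it so that the normalized spherical vector has norm one. For a datum $W$, let $\mathcal{I}_\rho W\in\widetilde\rho$ be the vector that represents $W'\mapsto\int_{U_s\backslash G_s}W\overline{W'}$. The map $\mathcal{I}_\rho$ is equivariant and factors over the places. Only the generic spectrum meets $F_W$. So Langlands' spectral decomposition and the uniqueness of Whittaker models give a positive measure $\nu$ on the isobaric sums $\rho$ such that
\begin{equation}\label{eq:spec}
\|F_W\|^2=\int\|\mathcal{I}_\rho W\|^2\,d\nu(\rho).
\end{equation}

\begin{lem}\label{lem:nu}
We have $\nu(\{\rho:\CC(\rho)\le D\})\ll D^{2s+2}$.
\end{lem}
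\begin{proof}
Fix $N_\rho=d\le D$. At $\ell\mid d$, the newvector with value $1$ at the identity has norm $O(1)$, by \cite{Mat} and \eqref{eq:LRS}. At infinity, Jana and Nelson \cite[Theorem 7]{JN} give a unit Whittaker function with real part $\gg1$ on a neighborhood of the identity. This neighborhood depends only on $D/d$ and has volume $\asymp(D/d)^{-s}$. Let $W$ be the datum generated by $\mathbf{1}_{K_1(d)}$ and a bump function on this neighborhood. Then $\|F_W\|\ll1$ and $\|\mathcal{I}_\rho W\|\gg D^{-s-\varepsilon}$. Apply \eqref{eq:spec} and sum over $d$.
\end{proof}

\section{Outline of the proof for Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The family}

Put $m=7r/5$ and $j=m-n$. Choose primes $c\asymp Q^{5/7}$ and $p\asymp Q^{\delta_0}$ that do not divide $N_\pi$. Here $\delta_0>0$ is so small in terms of $r$ that each factor $p^{O(1)}$ below is absorbed by the fixed power of $c$ next to it. Let $\chi$ run over the $p$ Dirichlet characters modulo $p^2$ of order dividing $p$. They are all even.

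Regard $w\in\F_p^r$ as a linear form on polynomials of degree less than $r$, by $\langle w,x^i\rangle=w_{i+1}$. For a monic $\Theta\in\F_p[x]$ of degree $r$, let $\tau$ be an integral lift of the companion matrix
\[
w\tau=(w_2,\dots,w_r,-\langle w,\Theta-x^r\rangle).
\]
Use the generic character $\psi(\sum_iu_{i,i+1}/(2p^2))$. Let $W_\Theta$ be the datum of norm one on $G_r(\A)$ with the following components.
\begin{itemize}
\item $W_\infty$ extends a fixed bump function near the identity in the lower triangular group.
\item $W_2$ is supported on $U_rK_2$. On $K_2$, it is a Whittaker function of a fixed cuspidal representation $\varsigma$ of $\GL_r(\F_2)$.
\item $W_p$ is supported on $U_r(1+pM_r(\Z_p))$, and $W_p(1+pX)=\psi(\tr(\tau X)/p)$.
\item $W_c$ is supported on $U_rK_1(c)$ and is right $K_1(c)$-invariant.
\item $W_\ell$ is the basic function at every other prime.
\end{itemize}
Write $F_\Theta=F_{W_\Theta}$. Every function of $K_2$-type $\varsigma$ has vanishing constant terms along all parabolic subgroups. In particular, $F_\Theta$ is cuspidal.

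Define
\[
\Pi^\chi(N)=\sum_{(k,2p)=1}\frac{\chi(k)\omega(k/N)}{\sqrt k}\Pi_k,\qquad D^\chi(Y)=\sum_{(k,2p)=1}\frac{\chi(k)\omega(k/Y)}{\sqrt k}T_k,
\]
where the weight may differ from one occurrence to the next. A \emph{sheet} of $g$ is a vector $\xi\in\Lambda(g)$ with $|\xi|\le2$ and $\xi g_c\equiv\e_r\pmod c$. After any of these operators have been applied to $F_\Theta$, only sheets with $\xi g_p\equiv\e_r\pmod p$ contribute to the Poincar\'e series. Two sheets differ by an element of $c\Lambda$, so there are at most $\theta_{c/4}(\Lambda)$ of them.

\subsection{Key propositions}

The first proposition says that the coefficients of $\pi$ put little mass on points with more than one sheet.

\begin{prop}\label{prop:A}
Let $N\le c^{0.985r}$, and let $W$ be $\Pi^\chi(N)W_\Theta$ or a fixed archimedean derivative of it. Then
\[
\int_{P_r(\Q)\backslash G_r(\A)}|f_W|^2(\theta_{c/4}-1)\ll c^{-1/6}.
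\]
Consequently $\|F_W\|\lesssim1$, and both $f_W$ and $F_W$ have norm $\ll c^{-1/12}$ on the set where $\theta_{c/4}>1$.
\end{prop}

The other two propositions concern functions of the form
\begin{equation}\label{eq:prod}
D^{\chi'}(Y_1)\cdots D^{\chi'}(Y_m)\Pi^\chi(N')F_\Theta,\qquad N'\le c^{0.421r},\quad Y_i\le c^{0.3005}.
\end{equation}
Their length is at most $c^{0.842r}$.

\begin{prop}\label{prop:H}
Every function \eqref{eq:prod} has norm $\lesssim1$.
\end{prop}

\begin{prop}\label{prop:O}
Let $F_{1,\Theta}$ and $F_{2,\Theta}$ have the form \eqref{eq:prod}, with operators that do not depend on $\Theta$. Let $h\not\equiv h'\pmod p$. For irreducible $\Theta$, let $\mathbf{z}_\Theta=(\tau+h)^j(\tau+h')^{-j}\in K_p$ act by right translation. Then
\[
p^{-r}\sum_{\Theta\ \mathrm{irreducible}}|\langle\mathbf{z}_\Theta F_{1,\Theta},F_{2,\Theta}\rangle|\lesssim p^{-1/2}.
\]
\end{prop}

The element $\mathbf{z}_\Theta$ comes from the root numbers at $p$.

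\begin{lem}\label{lem:eps}
There is a bijection $\chi\mapsto h_\chi$ onto the residues modulo $p$ with the following property. Let $\Theta$ be irreducible, and let $v\in\widetilde\sigma$ be a nonzero spectral component of $F_\Theta$. Then $(\sigma\chi)_p$ has conductor $p^{2r}$ and trivial $L$-factor. Moreover, $\epsilon_p(\sigma\chi)v$ is the translate of $v$ by $(\tau+h_\chi)/p^2$, up to a scalar of modulus one that depends only on $\Theta$ and $\chi$.
\end{lem}
\begin{proof}
Define $h_\chi$ by $\overline\chi_p(1+px)=\psi(h_\chi x/p)$, and put $\tau'=\tau+h_\chi$. In $\rho=(\widetilde\sigma\overline\chi)_p$, the vector $v$ transforms under $1+pX$ by $\psi(\tr(\tau'X)/p)$. Let $\Phi$ be the conjugate of this character, extended by zero to $M_r(\Q_p)$. Its Fourier transform is $p^{-r^2}\psi(\tr y)$ on $(1+pM_r(\Z_p))\tau'/p^2$, and zero elsewhere. The functional equation of \cite{GoJ} therefore reads
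\[
\gamma(z,\rho)v=\mathrm{const}\cdot p^{-2rz}\rho(\tau'/p^2)^{-1}v.
\]
By \eqref{eq:LRS}, the two $L$-factors in $\gamma(z,\rho)$ have no common pole, so both are trivial. Finally, $\epsilon_p(\sigma\chi)\epsilon(\rho)$ is the value of the central character of $\sigma_p$ at $-1$. This sign does not depend on $\chi$. We absorb it into the definition of $\epsilon_p(\sigma\chi)$, which affects only the factor $\epsilon_0(\sigma)$ in \eqref{eq:root} below.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The case $n=1$ is in \cite{HB}, so let $n\ge2$.

\emph{Step 1: reduction to a smooth sum.} For a weight $\omega$, put
\[
g(z)=\sum_{(k,2p)=1}\frac{\lambda_\pi(k)}{k^{1+z}}\overline{\omega(k/X)}.
\]
We will show that
\begin{equation}\label{eq:goal}
g(0)\lesssim p^{-1/(16nr)}\qquad\text{for }Q^{1/2}/p\le X\le pQ^{1/2}.
\end{equation}
By \eqref{eq:Li}, we have $g(it),g'(it)\lesssim1$ for all $X\le Q$. Now drop the condition $(k,2p)=1$. The terms whose $\{2,p\}$-part exceeds $\sqrt p$ contribute $\lesssim p^{-1/4}$. So \eqref{eq:goal} also bounds the unrestricted sum when $X\ge(Q/p)^{1/2}$. The approximate functional equation \cite{Har} then gives $L(1/2,\pi)\lesssim Q^{1/4}p^{-1/(16nr)}$, which proves the theorem.

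\emph{Step 2: the $m$-th power.} Let $(\upsilon_i)$ be the infinitesimal character of $\widetilde\pi_\infty$. Let $\mathcal{D}(z)$ be the central differential operator on $G_r(\mathbb{R})$ whose eigenvalue at the infinitesimal character $(\nu_{i'})$ is
\[
\prod_{i\le n}\prod_{i'\le r}\frac{\frac12-z+\upsilon_i+\nu_{i'}}{1+|\upsilon_i|}.
\]
It is a polynomial in $z$ with bounded coefficients. On $\widetilde\sigma_\infty$, it cancels all poles of $L_\infty(\frac12-z,\widetilde\pi\times\widetilde\sigma)$ in $\Real z<1/2$. The polynomial $\Delta(z)=\langle\mathcal{D}(z)W_\Theta,W_\Theta\rangle$ has degree at most $nr$, and it has a coefficient of size $\gg1$. This follows by compactness, since every limit of the operators $\mathcal{D}(z)$ has a nonzero scalar as its leading coefficient.

Fix a weight $\omega_0$ whose Mellin transform does not vanish on $[-i,i]$. Put
\[
\mathcal{A}^\chi(N)=\frac1{2\pi i}\int_{(2)}\widehat\omega_0(z)N^z\mathcal{D}(z)\sum_{(k,2p)=1}\frac{\chi(k)\Pi_k}{k^{1/2+z}}\,dz,
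\]
integrated term by term. This is a finite sum of operators $\Pi^\chi(N)$ composed with derivatives. Use the weight $\omega$ in $D^\chi(X)$, and set
\[
\mathcal{S}(N)=\langle\mathcal{A}^\chi(N)W_\Theta,D^\chi(X)^mW_\Theta\rangle.
\]
This does not depend on $\chi$ or $\Theta$, and it vanishes unless $N\asymp X^m$. Such $N$ are at most $c^{0.985r}$. Pairing with \eqref{eq:Wx} evaluates a symmetric polynomial at $x$, so it is multiplicative. Therefore
\[
\int_0^\infty\mathcal{S}(N)N^{-it}\frac{dN}N=\widehat\omega_0(it)\Delta(it)g(it)^m.
\]
Some $t\in[0,p^{-1/(16nr)}]$ has $|\Delta(it)|\gg p^{-1/16}$. Hence \eqref{eq:goal} follows from
\begin{equation}\label{eq:S}
\mathcal{S}(N)\lesssim p^{-1/4}.
\end{equation}

\emph{Step 3: functional equations.} Let $\Theta$ be irreducible. The spectral components of $F_\Theta$ lie in representations $\widetilde\sigma$ with $\sigma\in\mathfrak{F}_r$. Those with $\CC(\sigma_\infty)>Q^\varepsilon$ are negligible, since $W_\infty$ is smooth. The component $\sigma_2$ is a fixed supercuspidal representation, up to unramified twist. By this and Lemma \ref{lem:eps}, $L(z,\sigma\chi)$ and $L(z,\pi\times\sigma\chi)$ have trivial factors at $2$ and $p$.

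If $\sigma_c$ is unramified, then $X$ is far larger than $\CC(\sigma\chi)$, so the eigenvalue of $D^\chi(X)$ is negligible. Otherwise $\sigma_c$ has conductor $c$. In that case Lemma \ref{lem:GJ} shows that the series in $\mathcal{A}^\chi(N)$ acts by $L(\frac12+z,\pi\times\sigma\chi)$. Apply the functional equations. The gamma quotients have no poles in $\Real z\le0$, thanks to $\mathcal{D}(z)$. So the dual sums have lengths
\[
N'\lesssim Q^rc^np^{2nr}/N,\qquad Y\lesssim cp^{2r}/X,
\]
which lie within the ranges in \eqref{eq:prod}. Their weights depend on $\sigma_\infty$ but not on $\chi$. We separate $\sigma_\infty$ by a dyadic partition and Mellin inversion. Up to negligible errors, the eigenvalues of $\mathcal{A}^\chi(N)$ and $D^\chi(X)$ become superpositions of the eigenvalues of
\[
\epsilon(\pi\times\sigma\chi)\,\Pi^\chi(N')^*\qquad\text{and}\qquad\epsilon(\sigma\chi)\,D^\chi(Y)^*,
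\]
respectively. The superpositions have total mass $\lesssim1$, and their coefficients are bounded functions of $\sigma_\infty$. In particular, Proposition \ref{prop:H} gives $\|D^\chi(X)^mF_\Theta\|\lesssim1$.

Away from $p$, the character $\chi$ is unramified and the local conductors do not depend on $\sigma$. Since $\pi_p$ is unramified, it follows that
\begin{equation}\label{eq:root}
\epsilon(\pi\times\sigma\chi)\overline{\epsilon(\sigma\chi)}^{\,m}=\epsilon_0(\sigma)\epsilon_1(\chi)\epsilon_p(\sigma\chi)^{-j},\qquad|\epsilon_0|=|\epsilon_1|=1.
\end{equation}

\emph{Step 4: differencing.} Where $\theta_{c/4}=1$, each Poincar\'e series has at most one term. So Proposition \ref{prop:A}, \eqref{eq:Pieri}, and Step 3 give
\[
\mathcal{S}(N)=\langle\mathcal{A}^\chi(N)F_\Theta,D^\chi(X)^mF_\Theta\rangle+O(c^{-1/13}).
\]
Average this over $\chi$ and over irreducible $\Theta$, and insert Step 3. Write $\mathbf{D}^\chi=\prod_iD^\chi(Y_i)$ and $\mathbf{y}_\chi=((\tau+h_\chi)/p^2)^j$. By \eqref{eq:root} and Lemma \ref{lem:eps}, we obtain a superposition of the quantities
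\[
\mathbb{E}_\Theta\Big\langle\phi F_\Theta,\ \frac1p\sum_\chi\epsilon(\chi,\Theta)\,\mathbf{y}_\chi(\mathbf{D}^\chi)^*\Pi^\chi(N')F_\Theta\Big\rangle.
\]
Here $|\epsilon(\chi,\Theta)|=1$, and $\phi$ is a bounded spectral multiplier that does not depend on $\chi$. We have $\|F_\Theta\|=1$. The operators $\mathbf{D}^\chi$, their adjoints, and the $\mathbf{y}_\chi$ all commute. By the Cauchy--Schwarz inequality, the square of the absolute value of the last display is at most
\[
\frac1{p^2}\sum_{\chi,\chi'}\mathbb{E}_\Theta\big|\big\langle\mathbf{y}_\chi\mathbf{y}_{\chi'}^{-1}\mathbf{D}^{\chi'}\Pi^\chi(N')F_\Theta,\ \mathbf{D}^\chi\Pi^{\chi'}(N')F_\Theta\big\rangle\big|.
\]
The terms $\chi=\chi'$ contribute $\lesssim1/p$, by Proposition \ref{prop:H}. There are $\gg p^r$ irreducible $\Theta$, so the other terms contribute $\lesssim p^{-1/2}$, by Proposition \ref{prop:O}. This proves \eqref{eq:S}. \qed

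\section{Products of short Hecke polynomials}\label{sec:H}

We prove Proposition \ref{prop:H}, assuming Proposition \ref{prop:A}. It suffices to show that
\begin{equation}\label{eq:step}
\|D^\chi(Y)F\|\lesssim\|F\|\qquad(Y\le c^{0.3005})
\end{equation}
whenever $F$ is a partial product in \eqref{eq:prod}. In this section we suppress negligible errors.

All functions below have the same level as $F$ and type $\varsigma$ at $2$. They are supported on points that have a sheet and covolume at least $c^{-0.8425r}$. Their archimedean Lipschitz constants are $Q^{O(1)}$. Put $\Lambda^+=\Lambda+\Z\xi/c$, which does not depend on the sheet $\xi$. Multiplying by a function of $\Lambda$ or $\Lambda^+$ preserves the type at $2$, and so preserves cuspidality.

A \emph{short operator} is a sum $\mathcal{T}=\sum a(k)k^{-1/2}T_k$ or $\mathcal{T}=\sum a(k)k^{-1/2}S_k$ over $k\ll c^{0.3005}$ prime to $2p$, with $a(k)\lesssim1$. It carries values from a \emph{source} lattice $\Lambda'$ to \emph{target} lattices $\Lambda\supset\Lambda'$.

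\subsection{Two counting functions}

Fix a smooth $\Phi\ge0$ that is supported in the unit ball and equals $1$ near the origin. For $R\asymp c^{0.843}$, put
\[
\theta=\sum_{w\in\Lambda}\Phi(cwg_\infty),\qquad H=\max_VR^{r-\dim V}\covol(\Lambda^+/V),
\]
where $V$ runs over all rational subspaces. Then $\theta\asymp\theta_c$, and the derivatives of $\theta$ are $\ll\theta$. Also, $H$ is comparable to the number of $y\in(\Lambda^+)^*$ with $|y|\le R$. Taking $V=0$ shows that $H$ is large. From source to target, $\theta$ can only increase and $H$ can only decrease.

\begin{lem}\label{lem:two}
Let $\mathcal{T}$ be a short operator. The bound $|\langle\mathcal{T}F,F'\rangle|\lesssim\|F\|\|F'\|$ holds in each of the following cases.
\begin{enumerate}
\item For some $M$, we have $\theta\gg M$ on the support of $F$ and $\theta\ll M$ on that of $F'$.
\item For some $M$, we have $H\ll M$ on the support of $F$ and $H\gg M$ on that of $F'$.
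\end{enumerate}
\end{lem}
\begin{proof}
(1) A point with a sheet has $\asymp\theta$ vectors $\xi\in\Lambda$ with $\xi g_c\equiv\e_r\pmod c$ and $|\xi|\le3$. Divide $F$ among these vectors, using a smooth cutoff in $|\xi|\le4$. This writes $F$ as the Poincar\'e series of a cuspidal function $f$ on $P_r(\Q)\backslash G_r(\A)$, with $\|f\|^2\ll\|F\|^2/M$. On the support of $\mathcal{T}f$, the pullback of $F'$ has squared norm $\ll M\|F'\|^2$. So it remains to show that $\|\mathcal{T}f\|\lesssim\|f\|$.

Expand $f$ in the $W_\kappa$ at the primes $\ell\nmid2pc$. The level and the inverse covolume are $Q^{O(1)}$. Hence, on the support of the component $\kappa$, some archimedean simple root exceeds $|\kappa|^{1/r^2}Q^{-O(1)}$. The Lipschitz bound therefore gives $\sum_\kappa|\kappa|^{2/r^2}\|w_\kappa\|^2\ll Q^{O(1)}$. Now \eqref{eq:Pieri} proves the claim.

(2) Apply the same argument to $\mathcal{T}^*F'$, with the nonzero $y\in(\Lambda^+)^*$ of length $\ll R$ in place of the vectors $\xi$. This is legitimate because $\mathcal{T}^*$ is a short operator for the dual lattices.
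\end{proof}

\subsection{Inner and outer moves}

Let $E_R$ be the set of points at which one subspace $V$ gives at least twice the value of every other subspace in the definition of $H$. As a function of $\log R$, the function $\log H$ is convex and piecewise linear, with at most $r$ corners. So one of the values $R=8^ic^{0.843}$, $0\le i\le r$, is a factor of at least $\sqrt8$ away from every corner. For that value, the maximizer wins by a factor $\sqrt8$. This is clear against subspaces of other dimensions. Against a subspace $V'$ of the same dimension, it follows on comparing with $V\cap V'$ and $V+V'$, by the submodularity of covolumes. After a Lipschitz partition of unity, we may therefore assume that $F$ is supported on a single $E_R$.

By maximality, each sublattice of rank $i$ in $\Lambda^+/V$ has covolume at least $R^{-i}$. In particular, $V$ contains every vector of $\Lambda^+$ shorter than $1/R$. So $V$ contains the sheets, and $\Lambda^+/V=\Lambda/V$.

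Let $V$ be the subspace attached to the source $\Lambda'$. Call a move $\Lambda'\subset\Lambda$ \emph{inner} if $\Lambda/V=\Lambda'/V$, and \emph{outer} if $\Lambda\cap V=\Lambda'\cap V$. We use superscripts for the corresponding parts of an operator. An inner move preserves $E_R$, $V$, and $H$. Any other move divides $H$ by at least $2$. Each move factors uniquely as an inner move followed by an outer move. A composite of moves is inner exactly when each of them is. In terms of Dirichlet convolution, these facts give
\begin{equation}\label{eq:inout}
T=T^{\out}*T^{\inn},\qquad T^{\out}=T*S^{\inn}.
\end{equation}

The kernel of $\mathcal{T}^{\inn}$ is the kernel of $\mathcal{T}$ times a fixed bump function of $\log(H(\Lambda)/H(\Lambda'))$. Localize $H$ dyadically, and separate the variables in this bump function by Fourier inversion. Lemma \ref{lem:two}(2) then gives
\begin{equation}\label{eq:in}
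\|\mathcal{T}^{\inn}F\|\lesssim\|F\|.
\end{equation}

Let $\varphi_M$ be a smooth dyadic partition of unity in $\theta$. For $\mathcal{T}=\sum a(k)k^{-1/2}T_k$, we have
\begin{equation}\label{eq:split}
\mathcal{T}F=\sum_{M,M'}\sum_{k_0,k}\frac{a(k_0k)}{\sqrt{k_0k}}\varphi_{M'}T_k^{\out}\varphi_MT_{k_0}^{\inn}F.
\end{equation}
Call a term \emph{good} if $M'\le100M$, and \emph{bad} otherwise.

\begin{lem}\label{lem:good}
Suppose that $a$ is supported on primes, or that $a(k)=\chi(k)\omega(k/Y)b(k)$, where $b\lesssim1$ is a constant plus a completely additive function. Then the sum of the good terms in \eqref{eq:split} has norm $\lesssim\|F\|$.
\end{lem}
\begin{proof}
Insert the second identity in \eqref{eq:inout}. By the hypothesis and Mellin inversion, we may separate the three variables in $a$. We are left with functions $\varphi_{M'}\mathcal{T}_2\mathcal{T}_1^{\inn}\varphi_M\mathcal{T}_0^{\inn}F$, where the $\mathcal{T}_i$ are short operators. The function to which $\mathcal{T}_2$ is applied is supported on $\theta\gg M$. Use \eqref{eq:in} twice and Lemma \ref{lem:two}(1) once.
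\end{proof}

In a bad term, the target contains a vector $w\notin V$ with $|w|\le1/c$. Since $kw$ lies in the source, we have $k|w|\ge1/R$. So bad terms require
\begin{equation}\label{eq:Y0}
k\ge Y_0:=c/R\asymp c^{0.157}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:H}}

Let $\ell$ run over the primes in $[c^{0.152},2c^{0.152}]$, and put
\[
\varpi(k)=\Big(\sum_\ell\frac1\ell\Big)^{-1}\sum_\ell v_\ell(k).
\]
Insert $1=\varpi(k)+(1-\varpi(k))$ to write $D^\chi(Y)=D^\sharp+D^\flat$. In $D^\sharp$ we have $k=\ell k'$ with $k'<\ell$, so $T_k=T_\ell T_{k'}$. Thus $D^\sharp$ is a superposition of products of two operators, each of length less than $Y_0$. These have no bad terms, by \eqref{eq:Y0}. Lemma \ref{lem:good} gives $\|D^\sharp F\|\lesssim\|F\|$.

For $D^\flat$, let $F'=D^\flat F$, formed from the original smooth function $F$. We claim that the bad terms of \eqref{eq:split} have negligible inner product with $F'$. Given this, Lemma \ref{lem:good} yields $\|F'\|^2\lesssim\|F\|\|F'\|$, and \eqref{eq:step} follows.

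Fix $M$, $M'$, $k_0$, and the source $(\Lambda',g_\infty)$ of the outer move. Write $\theta=\theta_V+\sum_\zeta\theta_\zeta$ at the target. Here $\theta_V$ is the part of the sum over $V$, and $\theta_\zeta$ is the part over the nonzero vectors on a line $\Q\zeta\not\subset V$, with $\zeta\in\Lambda'$ primitive. In a bad term we have $\theta_V\le\theta/2$. We distribute the target among the lines, with the weights $\theta_\zeta/(\theta-\theta_V)$. Only $Q^{O(1)}$ lines occur, so we may fix $\zeta$.

Define $k_1$ by $\Lambda\cap\Q\zeta=\Z\zeta/k_1$, write $k=k_1k_2$, and fix $k_2$ as well. Let $\mathcal{L}(k_1)$ be the set of outer targets with these invariants, and put
\[
\mathcal{G}(\Lambda,g_\infty)=\overline{F'}\varphi_{M'}\frac{\theta_\zeta}{\theta-\theta_V},\qquad\mathcal{G}(k_1)=\sum_{\Lambda\in\mathcal{L}(k_1)}\mathcal{G}(\Lambda,g_\infty).
\]
Let $\bar\zeta\in\Lambda'/V$ be the image of $\zeta$. Write $\bar\zeta=d\zeta_0$ with $\zeta_0$ primitive, and put $d_\infty=|\zeta|/|\bar\zeta|$. We have $R|\zeta_0|\ge1$. A nonzero term has $|\zeta|\le k_1/c$, so
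\begin{equation}\label{eq:dd}
d\,d_\infty R|\zeta_0|\le k_1/Y_0.
\end{equation}
Hence $d$ and $k_0k_2$ are $\ll Y/Y_0\ll c^{0.144}$, and they are smaller than the primes $\ell$.

First, $\mathcal{G}(\Lambda,g_\infty)$ is invariant under the real points of $\mathcal{U}(V+\Q\zeta,\Q\zeta)$, up to a negligible error. Indeed, this group fixes the sheets, so the period in Lemma \ref{lem:torus} is $\mathfrak n=2p^2$. Sublattices of rank two in $\Lambda'/V$ have covolume at least $R^{-2}$. With \eqref{eq:dd}, this gives
\[
\mu_1\big(\Lambda/(V+\Q\zeta)\big)\ge\frac1{k_2R^2|\zeta_0|}\gg\frac{Y_0}{RY}\gg\frac{c^{0.01}}c.
\]
On the other hand, $|\zeta/k_1|\le1/c$ unless $\theta_\zeta$ vanishes on the whole orbit. So Lemma \ref{lem:torus} applies.

Next, let $k_1'\equiv k_1\pmod{2p^2d}$. Choose $y\in(\Lambda'/V)^*$ with $y(\zeta)=d$, and put
\[
\gamma=1+\frac{k_1'-k_1}{dk_1}\,y\zeta.
\]
This rational matrix fixes $V$ pointwise and sends $\zeta/k_1'$ to $\zeta/k_1$. It carries $\Lambda'+\Z\zeta/k_1'$ onto $\Lambda'+\Z\zeta/k_1$, and hence $\mathcal{L}(k_1')$ onto $\mathcal{L}(k_1)$. It also preserves the level structures at $2$, $p$, and $c$. Therefore
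\[
\mathcal{G}(k_1')=\sum_{\Lambda\in\mathcal{L}(k_1)}\mathcal{G}(\Lambda,\gamma^{-1}g_\infty).
\]
By the invariance just proved, we may replace $y/d$ by the shortest real form $y_0$ that kills $V$ and has $y_0(\zeta)=1$. Then $\gamma$ becomes $\exp(\log(k_1'/k_1)\,y_0\zeta)$, and $y_0\zeta$ has norm $d_\infty$.

On each residue class modulo $2p^2d$, the function $\mathcal{G}(k_1)$ thus agrees with a smooth function that varies on the scale $k_1/d_\infty$. By \eqref{eq:dd}, this scale exceeds $2p^2d\ell$ by a factor $\gg Y_0/(p^2\ell)\ge c^{0.004}$. Apply Poisson summation to
\[
\sum_{(k_1,2p)=1}\chi(k_1)\,\omega(k_0k_1k_2/Y)\,k_1^{-r/2}\,\mathcal{G}(k_1)\,(1-\varpi(k_1)).
\]
Only the zero frequency survives. So the sum over the multiples of $\ell$ is $1/\ell$ times the full sum, and the contributions of $1$ and $\varpi$ cancel. This proves the claim. \qed

\section{Orthogonality of the twists}\label{sec:O}

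In this section, $u=31r/200$. We first show that the very short vectors all satisfy one linear recurrence modulo $p$.

\begin{lem}\label{lem:rec}
For each $g$, either $F_{2,\Theta}(g)$ is negligible for all $\Theta$, or there is a nonzero $\Gamma\in\F_p[x]$ with $\deg\Gamma\le r-u$ such that
\[
\langle wg_p,\Gamma b\rangle=0\qquad\text{whenever }w\in\Lambda(g),\ |w|\le4/c,\ b\in\F_p[x],\ \deg b<u.
\]
\end{lem}
\begin{proof}
Write $F_{2,\Theta}=F_W$, and put $f_i(g)=\sum_{\gamma\in U_i(\Q)\backslash P_i(\Q)}W(\diag(\gamma,1)g)$. Then $f_r=f_W$ and $f_1=W$. Each $f_i$ is a sum of $Q^{O(1)}$ left translates of $f_{i-1}$ by elements of $G_{i-1}(\Q)$. Suppose that $F_W(g)$ is not negligible. After multiplying $g$ on the left by a rational matrix, we may assume that no $f_i(g)$ is negligible. Using $U_r(\Q)$, we may also assume that $g_p\equiv1\pmod p$.

Let $\Lambda_i$ be the projection of $\Lambda(g)$ to the first $i$ coordinates, with the quotient norm. Since $W(g)\ne0$, its covolume is $\gg c^{-0.842r}$. Let $V_i$ be the span of the vectors of $\Lambda_i$ of length at most $\eta_i=4c^{-1+(r-i)/(1000r)}$. Let $\overline V_i\subset\F_p^i$ be the reduction of $\Lambda_i\cap V_i$. Deleting the last coordinate maps $\overline V_i$ into $\overline V_{i-1}$. We claim that deleting the first coordinate does so too.

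Take $w\in\Lambda_i\cap V_i$ and $y\in(\Lambda_{i-1}/V_{i-1})^*$. Put $\gamma=1+2p\,yw\in P_i(\Q)$, so that $f_i(\gamma g)=f_i(g)$. The function $f_i$ transforms by $\psi$ under the unipotent radical of type $(i,1,\dots,1)$, and $P_i$ fixes this character. By the Iwasawa decomposition, the effect of $\gamma$ at each place therefore depends only on its action on $\Lambda_i$. At the finite places other than $p$, it has no effect. At infinity, its effect is negligible by Lemma \ref{lem:torus}, since $\eta_i/\eta_{i-1}=c^{-1/(1000r)}$. At $p$, it multiplies $f_i$ by $\psi(2w\tau y/p)$. As $f_i(g)$ is not negligible,
\[
w\tau y=\sum_{a<i}w_{a+1}y_a\equiv0\pmod p.
\]
This proves the claim.

Now take $i=r-u+1>0.845r$. Then $\eta_i^i\ll c^{-0.844r}$ is much smaller than $\covol\Lambda_i$, so $V_i$ is a proper subspace. Let $\Gamma$ be a nonzero polynomial of degree less than $i$ that is annihilated by $\overline V_i$. Every block of $i$ consecutive coordinates of a vector in $\overline V_r$ lies in $\overline V_i$. The lemma follows.
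\end{proof}

If $z$ is a rational function that is regular at the roots of $\Theta$, then $\langle\e_rz(\tau),b\rangle$ is the sum of the residues of $zb/\Theta$ at those roots. We use this with $z=(x+h')^j/(x+h)^j$. Translate $x$ so that $z=(x+a)^j/x^j$, with $a\ne0$. Call a pair $(\Gamma,\Theta)$ with $\Theta(0)\ne0$ \emph{resonant} if
\begin{equation}\label{eq:res}
\operatorname*{res}_{x=0}\frac{(x+a)^j}{x^j}\frac{\Gamma b}{\Theta}=0\qquad\text{whenever }\deg b\le u-2.
\end{equation}
For such $b$, we have $\deg\Gamma b\le r-2$, so there is no residue at infinity. By the residue theorem, \eqref{eq:res} holds whenever $\e_rz(\tau)-\e_r$ annihilates these polynomials $\Gamma b$. By a \emph{$\Gamma$-class} we mean a set $\{\Theta+\Gamma b':\deg b'\le u-2\}$.

\begin{lem}\label{lem:alg}
There is a set $\mathcal{X}$ of $O(p^{r-1})$ polynomials with the following property. Let $\Gamma\ne0$ have degree at most $r-u$. In each $\Gamma$-class, the resonant $\Theta\notin\mathcal{X}$ have proportion $O(1/p)$.
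\end{lem}
\begin{proof}
On a class, the left side of \eqref{eq:res} is a rational function of bounded degree in the coefficients of $b'$. Unless it vanishes identically for every $b$, the resonant proportion is $O(1/p)$. Let $\mathcal{X}$ be the set of $\Theta$ with $\Theta(0)\ne0$ for which some $\Gamma$ gives identical vanishing. Expand in $b'$ and polarize, using $p>j$. For such $\Theta$ and $\Gamma$, and for $1\le t\le j$, the residue of $(x+a)^jx^{-j}(\Gamma/\Theta)^tb$ vanishes whenever $\deg b\le t(u-2)$.

Write $\Gamma=x^k\Gamma_0$ with $\Gamma_0(0)\ne0$, and put $\Psi=\Gamma_0/\Theta$. The condition for $t$ says that the coefficient of $x^i$ in $(x+a)^j\Psi^t$ vanishes when
\begin{equation}\label{eq:range}
j-kt-1-t(u-2)\le i\le j-kt-1.
\end{equation}
This is impossible if the range contains $0$. Each positive $i$ in the range determines the $i$-th Taylor coefficient of $\Psi$ from the earlier ones. There are at most $p^{r-u-k+1}$ choices of $\Gamma_0$. Given $\Gamma_0$, the first $r$ coefficients of $\Psi$ determine $\Theta$. Recall that $j=1.4r-n$ and $u=0.155r$, so that $k\le r-u<j$.

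If $k<j/3$, take the largest $t\le j$ with $kt<j$. Then $t\ge3$. Either $k=0$ and $t=j$, or $j-kt\le j/4<3(u-2)$. In both cases \eqref{eq:range} contains $0$, so this does not occur.

If $j/3\le k<j/2$, the ranges for $t=1$ and $t=2$ are disjoint and lie below $r$. They impose $3u-4$ conditions. This leaves at most $p^{2r-4u-k+5}\le p^{r-1}$ polynomials $\Theta$.

If $k\ge j/2$, the range for $t=1$ imposes $u-1$ conditions. This leaves at most $p^{2r-2u-k+2}\le p^{0.99r+n+2}\le p^{r-1}$ polynomials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:O}]
Fix $g$, and let $\Gamma$ be given by Lemma \ref{lem:rec}. The term of $F_{2,\Theta}(g)$ indexed by a sheet $\xi$ depends on $\Theta$ only through the factor
\[
\psi\big(-\langle(\xi g_p-\e_r)/p,\ \Theta-x^r\rangle/p\big).
\]
Two contributing sheets differ by $pcw$, where $w\in\Lambda(g)$ and $|w|\le4/c$. So adding $\Gamma b'$ to $\Theta$ multiplies all the terms by the same phase. Thus $|F_{2,\Theta}(g)|$ is constant on $\Gamma$-classes.

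Suppose that $F_{2,\Theta}(g)$ and $F_{1,\Theta}(g\mathbf{z}_\Theta)$ are both nonzero. Then $g$ has sheets $\xi$ and $\xi'$ with $\xi g_p\equiv\e_r$ and $\xi'g_p\equiv\e_r\mathbf{z}_\Theta^{-1}$ modulo $p$. Lemma \ref{lem:rec}, applied to $(\xi'-\xi)/c$, shows that $(\Gamma,\Theta)$ is resonant. By Lemma \ref{lem:alg} and Proposition \ref{prop:H},
\[
\sum_{\Theta\ \mathrm{irreducible}}\int_{F_{1,\Theta}(g\mathbf{z}_\Theta)\ne0}|F_{2,\Theta}(g)|^2dg\ll\frac1p\sum_{\Theta}\|F_{2,\Theta}\|^2+\sum_{\Theta\in\mathcal{X}}\|F_{2,\Theta}\|^2+1\lesssim p^{r-1}.
\]
Since $\|F_{1,\Theta}\|\lesssim1$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The mass on lattices with a short vector}\label{sec:A}

It remains to prove Proposition \ref{prop:A}. This section does not use Sections \ref{sec:H} and \ref{sec:O}. We now use the standard generic character. For $n<s\le r$, let $f_s=f_{\Pi(N)W}$ on $[P_s]$, where $W$ is basic at every prime. The component $W_\infty$ ranges over a bounded set of test functions, which may grow from one step to the next. Each estimate below therefore depends on only finitely many derivatives of $W_\infty$.

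\begin{prop}\label{prop:sph}
If $C^{1.35}\le Q\le C^{1.45}$ and $N\le C^{0.99r}$, then
\[
\int_{[P_r]}|f_r|^2(\theta_C-1)\ll C^{-1/4}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:A}, assuming Proposition \ref{prop:sph}]
By the Iwasawa decomposition, the integral is an average of integrals over $[P_r]$. On $P_r$, the component at $c$ is spherical. A rational diagonal matrix converts our generic character into the standard one.

The components at $2$ and $p$ are then combinations of $p^{O(1)}$ right translates of the basic function, with coefficients and matrices of height $p^{O(1)}$. To see this, note that translation by the last column multiplies a datum by an additive character of the last row of $G_{r-1}$. So Fourier inversion restricts that row to a small neighborhood of $\e_{r-1}$. Repeating this with the earlier columns, and successively coarser neighborhoods, produces a bump at the identity at polynomial cost. Similarly, the component at infinity is a sum of $p^{O(1)}$ translates of functions with fixed support and with derivatives polynomial in $p$. Removing the Euler factors at $2$ and $p$ amounts to applying a Hecke polynomial of bounded degree.

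These translations distort the lattices by at most $p^{O(1)}$. So Proposition \ref{prop:sph}, applied to $\pi\otimes\chi$ with $C=c/p^{O(1)}$, bounds the integral by $p^{O(1)}c^{-1/4}$. The remaining assertions follow from the Cauchy--Schwarz inequality over the sheets.
\end{proof}

We first prove a bound that loses a factor $C^{O_n(\log r)}$. This handles lattices with many independent short vectors. We then treat the remaining lattices through constant terms.

\subsection{A crude bound}

In this subsection, we assume only that $C^{4/3}\le Q\le C^{3/2}$. Let $\mathcal{E}_s(N)$ be the supremum of $\int_{[P_s]}|f_s|^2\theta_C$ over the weights and the components $W_\infty$.

\begin{lem}\label{lem:crude}
If $n<s\le r$ and $N\le C^{s-n-1}$, then $\mathcal{E}_s(N)\ll C^{B\log r}$.
\end{lem}

The proof uses a form of the approximate functional equation that tolerates an arbitrary short Euler product.

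\begin{lem}\label{lem:afe}
Let $\rho$ have rank $s$, with $\CC(\rho)\le C^{1.01}$. Let
\[
A(z)=\sum_k\frac{a(k)}{k^{1/2+z}}=L(\tfrac12+z,\pi\times\rho)Z(z),
\]
where $Z(z)=\prod_\ell Z_\ell(\ell^{-z})$ for polynomials $Z_\ell$ with $\prod_\ell\ell^{\deg Z_\ell}\le C^{3n}$. If $|t|\le Q^\varepsilon$, then
\[
|A(it)|\ll C^B\int_{1/Q}^{C^{4s/5+B}}\Big|\sum_k\frac{a(k)}{k^{1/2+it}}e^{-\frac14\log^2(k/N)}\Big|\frac{dN}N,
\]
up to a negligible multiple of the largest coefficient of $Z$.
\end{lem}
\begin{proof}
We may twist so that $t=0$, and we suppress the negligible errors. Let $0<\eta\le1/4$. Put $\mathfrak q=C^{3s/2+2n}$, and let $\mathsf{M}(x)$ be the supremum of $|A(z)e^{z^2}|$ on $\Real z=x$. The Gaussian allows us to restrict to $|z|\le\log Q$.

Bound $\log|A(z)e^{z^2}|$ on $\Real z=-\eta/2$ by its Poisson integral over the boundary of the strip $|\Real z|\le\eta$. The left edge has harmonic measure $3/4$. There we use the functional equation to compare $|A(-\eta+iv)|$ with $|A(\eta+iv)|$. The conductor contributes $\mathfrak q^\eta$. The $O(1)$ nearby poles of the gamma factors contribute integrable logarithmic singularities. Each root $\beta$ of $Z_\ell$ contributes
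\[
\frac{|\ell^{\eta-iv}-\beta|}{|\ell^{-\eta-iv}-\beta|}\le\ell^{2\eta}\Big(1+O\Big(\frac{\eta}{\operatorname{dist}(v,v_\beta+2\pi\Z/\log\ell)}\Big)\Big)
\]
for some real $v_\beta$. Harmonic measure has density $\ll1/\eta$ and decays exponentially on the scale $\eta$. So the logarithm of the right side has integral $O(\log\ell)$, with an absolute constant. Hence there is $B_0\ge1$, independent of $\eta$ and $s$, such that
\[
\mathsf{M}(-\eta/2)\ll\mathfrak q^{3\eta/4}C^{B_0}\mathsf{M}(\eta).
\]
By the maximum principle, $\mathsf{M}(0)$ satisfies the same bound.

Put $\Sigma(N)=\frac1{2\pi i}\int_{(0)}A(z)e^{z^2}N^zdz$. Then
\[
\mathsf{M}(\eta)\le\int_0^\infty|\Sigma(N)|N^{-\eta}\frac{dN}N,\qquad\Sigma(N)\lesssim N^{-\eta/2}\mathsf{M}(-\eta/2).
\]
The range $N\ge\mathfrak q^{1/2}C^{B_0/\eta}$ therefore contributes $\lesssim C^{-B_0/2}\mathsf{M}(\eta)$ to the integral, and it may be dropped. In the remaining range, $\Sigma(N)$ is a constant multiple of the sum in the statement. The part with $N<1/Q$ is negligible. Finally, take $\eta=\min(1/4,20B_0/s)$. Then $\mathfrak q^\eta\le C^B$ and $\mathfrak q^{1/2}C^{B_0/\eta}\le C^{4s/5+B}$.
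\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
For an integer $d\le C$, put $\Phi_d=\mathbf{1}_{d\widehat\Z^s}\otimes\Phi_\infty(\,\cdot\,C/d)$, where $\Phi_\infty$ is a fixed bump function with small support. For $W$ on $G_s(\A)$ that is basic at every prime, put $W^d(g)=W(g)\Phi_d(\e_sg-\e_s)$. Let $\mathcal{F}_s(N)$ be the supremum of $C^s\|F_{\Pi(N)W^d}\|^2$ over $d$, the weights, and $W_\infty$. For $s>n$, we prove
\begin{align}
\mathcal{F}_s(N)&\ll\mathcal{E}_s(N),\qquad\mathcal{E}_{s+1}(N)\ll\mathcal{E}_s(N)\lesssim N,\label{eq:a}\\
\mathcal{E}_{s+1}(N)&\ll C^{-1}\mathcal{E}_s(N)+\mathcal{F}_s(N),\label{eq:b}\\
\mathcal{F}_s(N)&\ll1+C^B\max_{N'\le C^{4s/5+B}}\mathcal{F}_s(N')\qquad(N\le C^r).\label{eq:c}
\end{align}

The Poincar\'e series in $\mathcal{F}_s$ has $\ll\theta_C$ terms, and the support of $\Phi_d$ has volume $\asymp C^{-s}$. This gives the first bound in \eqref{eq:a}. The last bound there follows from $\theta_1\ll N$. Let $\mathsf{n}(x)$ be the unipotent matrix with last column $x\in\A^s$. For $a\in G_s(\A)$, we have
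\begin{equation}\label{eq:Fourier}
f_{s+1}(a\,\mathsf{n}(x))=|\det a|^{1/2}\sum_{\gamma\in U_s(\Q)\backslash G_s(\Q)}(\Pi(N)W)(\gamma a)\psi(\e_s\gamma ax),
\end{equation}
with a datum $W$ of rank $s$ of the same kind. Parseval's identity in $x$ now gives the following \emph{descent} property. The integral of $|f_{s+1}|^2$ against a function of $\Lambda/\Q\e_{s+1}$ is an average of integrals of $|f_s|^2$ against the same function of $\Lambda$, with norms rescaled by bounded factors. Since $\e_{s+1}$ is primitive, $\theta_C(\Lambda)\le\theta_C(\Lambda/\Q\e_{s+1})$. This completes the proof of \eqref{eq:a}.

For \eqref{eq:b}, use the last expression in \eqref{eq:theta}. The forms $y$ with $y(\e_{s+1})=0$ contribute $\asymp C^{-1}\theta_C(\Lambda/\Q\e_{s+1})$, which gives the first term by descent. The forms with $y(\e_{s+1})=\pm d\ne0$ unfold to give
\[
\ll\frac N{C^{s+1}}\int_{\mathcal{B}}\int_{[G_s]}|f_{s+1}(a\,\mathsf{n}(x))|^2\,da\,dx,\qquad\mathcal{B}=d^{-1}\widehat\Z^s\times\{|x_\infty|\le C/d\}.
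\]
We have $|\widehat\Phi_d|\gg C^{-s}$ on $\mathcal{B}$, and $|\det a|\asymp1/N$. By \eqref{eq:Fourier} and Plancherel's theorem on $\A^s$, the last display is
\[
\ll C^{s-1}\int_{\A^s}\int_{[G_s]}\Big|\sum_\gamma(\Pi(N)W)(\gamma a)\Phi_d(\e_s\gamma a-v)\Big|^2\,da\,dv.
\]
Here $v$ lies in a fixed compact set, it is primitive modulo $d$, and $|v_\infty|\asymp1$. A bounded right translation therefore replaces $v$ by $\e_s$. So each $d\le C$ contributes $\ll\mathcal{F}_s(N)/C$, and \eqref{eq:b} follows.

For \eqref{eq:c}, use \eqref{eq:spec}. The right derivative $E_{ii'}$ costs $O(1)$ on $W^d_\infty$ if $i<s$, and $O(C/d)$ if $i=s$. By repeated use of Lemma \ref{lem:Cap}, the $\rho$ with $\CC(\rho_\infty)>Q^\varepsilon C/d$ are negligible. Since $N_\rho\mid d$, we may assume that $\CC(\rho)\le C^{1.01}$. Consider a coordinate of
\[
\sum_kk^{-1/2-z}\,\Pi_k\mathcal{I}_\rho W^d
\]
in an orthonormal basis of pure tensors. By Lemma \ref{lem:GJ} and \eqref{eq:naive}, it has the form required in Lemma \ref{lem:afe}. Write $\Pi(N)$ as a Mellin integral on $\Real z=0$ and apply that lemma. Then square, sum over the basis, and integrate over $\rho$. The coefficients of $Z$ are controlled by the $a(k)$ with $k\le C^{3n}$, whose mean square is $Q^{O(1)}$. So the errors remain negligible, and we obtain \eqref{eq:c}.

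Let $\mathcal{F}_s^*$ be the maximum of $1$ and the $\mathcal{F}_{s'}(N)$ with $n<s'\le s$ and $N\le C^r$. Iterating \eqref{eq:b} down to rank $n+1$ gives
\[
\mathcal{E}_s(N)\lesssim NC^{n+1-s}+\mathcal{F}_s^*.
\]
If $s$ is large in terms of $n$, then $s'=\lfloor9s/10\rfloor$ satisfies $s'-n-1\ge4s/5+B$. So \eqref{eq:a} and \eqref{eq:c} give $\mathcal{F}_s(N)\lesssim C^B\mathcal{F}_{s'}^*$. For the remaining $s$, they give $\mathcal{F}_s^*\ll C^B$. Hence $\mathcal{F}_r^*\ll C^{B\log r}$, and the lemma follows.
\end{proof}

\subsection{Constant terms}\label{subsec:CT}

We return to the hypotheses of Proposition \ref{prop:sph}. Put $s_0=\lceil1000B\log r\rceil$, with $B\ge1$ as in Lemma \ref{lem:crude}.

\begin{lem}\label{lem:CT}
Let $1\le s\le s_0$ and $r-s_0\le r'\le r$. Then
\[
\int_{[P_{r'}]}\sum_V\frac{|c_Vf_{r'}|^2}{\covol(\Lambda\cap V)}\lesssim Q^{s/2},
\]
where $V$ runs over the subspaces of dimension $s$ with $\e_{r'}\notin V$ and $\covol(\Lambda\cap V)\le1$.
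\end{lem}
\begin{proof}
Put $u=r'-s$, $P=P_{r'}$, and $\e=\e_{r'}$. Let $V$ be the span of $\e_1,\dots,\e_s$, and let $J=(G_s\times U_u)\mathcal{U}_V$. Write $1/\covol(\Lambda/V)=M=\prod_vM_v$, where each local factor is left $J$-invariant. On the support of $f_{r'}$, we have $\covol(\Lambda\cap V)\asymp M/N$. Define, locally or globally,
\[
\mathcal{R}W(g)=\mathcal{I}_\rho\Big(a\mapsto|\det a|^{\frac{u-1}2}\int_{\mathcal{U}_V}W(v\diag(a,1)g)\,dv\Big).
\]
For fixed $g$, the integrand has compact support in $(a,v)$ modulo $U_s$. This is seen from the minors of the bottom rows. The power of $|\det a|$ makes $\|\mathcal{R}W\|^2$ a density on $J\backslash P$. We give the image of $P(\Z_\ell)$ volume one. Unfold the sum over $V$, and apply Lemma \ref{lem:const}, Parseval's identity on $[P_u]$, and \eqref{eq:spec}. The quantity to be bounded is then
\begin{equation}\label{eq:CT}
\ll N\int\int_{\substack{J(\A)\backslash P(\A)\\M\ll N}}M^{-1}\|\mathcal{R}\Pi(N)W\|^2\,d\nu(\rho).
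\end{equation}

\emph{A local $L^2$ bound.} At each place $v$, we claim that
\begin{equation}\label{eq:iso}
\int_{J\backslash P}\|\mathcal{R}W\|^2\le\gamma_v\|W\|^2,
\end{equation}
where $\gamma_v\ll1$, and $\gamma_\ell=(1+O(1/\ell))L_\ell(1,\rho\times\widetilde\rho)$ if $\rho_\ell$ is unramified. We use induction on $u$.

If $u=1$, then $J\backslash P=\{\mathsf{n}(x)\}$ and $W(a\,\mathsf{n}(x))=W(a)\psi(\e_sax)$. Fiber the integral defining $\mathcal{I}_\rho$ over $w=\e_sa$. This shows that $\mathcal{R}W(\mathsf{n}(x))$ is the Fourier transform of a $\widetilde\rho$-valued function of $w$. The invariant norm of $\widetilde\rho$ can be computed on any one fiber. So the norm of the value at $w$ is at most the $L^2$-norm of $W$ on that fiber. Plancherel's theorem gives \eqref{eq:iso}.

If $u>1$, let $x$ consist of the first $s$ entries of the last column. Let $w$ be the row of $\mathcal{U}_V$ with index $r'-1$. Moving $\mathsf{n}(x)$ past $\mathcal{U}_V$ produces the factor $\psi(wx)$. Plancherel's theorem in $x$ therefore replaces the square of the $w$-integral by the $w$-integral of the square. The result is the left side of \eqref{eq:iso} for $u-1$, integrated over $P_{r'-1}\backslash G_{r'-1}$. This completes the induction.

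Each change of measure above costs $1+O(1/\ell)$. The factor $L_\ell(1,\rho\times\widetilde\rho)$ comes from our rescaling of the unramified norms.

\emph{The archimedean place.} Using $J$, we may arrange the rows of $g$ as follows. The first $s$ rows are orthonormal, and $\e$ is orthogonal to the first $s-1$ of them. The next $u-1$ rows are orthogonal to all the others, with lengths $y_1,\dots,y_{u-1}$. Let $y_u$ be the distance from $\e$ to the span of the first $s$ rows. Then $M_\infty=1/(y_1\cdots y_u)$.

The left derivative along $X\in\operatorname{Lie}J$ equals the right derivative along $g^{-1}Xg$. For $E_{ii'}\in\mathfrak{gl}_s$, the latter has norm $O(1)$ if $i<s$, and $O(1/y_u)$ if $i=s$. The $i$-th simple root vector of $U_u$ acts by a nonzero constant. Modulo $\operatorname{Lie}\mathcal{U}_V$, its conjugate has norm $y_{i+1}/y_i$. With Lemma \ref{lem:Cap}, differentiating $W_\infty$ thus gains any power of $1/(y_u\CC(\rho_\infty))$ or of $y_{i+1}/y_i$. The ratio $M_\infty/\CC(\rho_\infty)^u$ is a product of positive powers of these quantities. Hence, for every $A\ge0$,
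\begin{equation}\label{eq:arch}
\|\mathcal{R}W_\infty(g)\|\ll_A\Big(\frac{M_\infty}{\CC(\rho_\infty)^u}\Big)^A\sum_\partial\|\mathcal{R}\partial W_\infty(g)\|,
\end{equation}
with finitely many derivatives $\partial$. By \eqref{eq:iso}, it follows that $\int M_\infty^{-1}\|\mathcal{R}W_\infty\|^2\ll\CC(\rho_\infty)^{-u}$.

\emph{The finite places.} A spherical function on $P(\Q_\ell)$ is a function of the local lattices $\Lambda$ in which $\e$ is primitive. Write $M_\ell=\ell^e$. Let $\ell^b$ be the exact power of $\ell$ dividing the image of $\e$ in $\Lambda/V$. The stabilizer of $\Lambda$ in $J$ maps onto a group containing a conjugate of $K_1(\ell^b)\subset G_s$ and the stabilizer of $\Lambda/V$ in $U_u$. The first forces $b\ge v_\ell(N_\rho)$ on the support of $\mathcal{R}W$. The second forces the exponents of $\Lambda/V$ to be dominant, and the smallest of them is $b$. So the support satisfies
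\begin{equation}\label{eq:supp}
e\ge ub,\qquad b\ge v_\ell(N_\rho).
\end{equation}
With $W_x$ as in \eqref{eq:Wx} and $\beta=\alpha_\rho(\ell)$, put
\[
\mathcal{N}(x)=\prod_{i,i'}(1-x_i\beta_{i'}\ell^{-1/2})\cdot\mathcal{R}W_x.
\]
Let $\mathcal{N}_{e,b}$ be its restriction to the lattices with invariants $e$ and $b$.

We claim that $\mathcal{N}_{e,b}$ is a polynomial in $x$ of total degree at most $e+nb$. The map $\mathcal{R}$ commutes with each operator $\sum_ax_i^aT_{\ell^a}$. In this operator, group the sublattices $\Lambda'\ni\e$ according to $\Lambda'/V$, which has invariants $e'\le e$ and $b'\le b$. Modulo $\mathcal{U}_V$, such a sublattice is determined by its intersection with $V+\Q_\ell\e$. In suitable coordinates on $V$, these intersections are
\[
\Z_\ell^sa+\Z_\ell\,\ell^{-b'}(\e+\e_sa),\qquad a\in K_1(\ell^{b'})\backslash\mathcal{M}(b'),
\]
and each occurs $|\det a|^{1-u}$ times. So the sum over one group is $x_i^{e-e'}$ times the integral in Lemma \ref{lem:GJ} at $x_i\ell^{-1/2}$, up to a constant. After the $L$-factor is removed, each of the $n$ operators raises the degree by at most $e-e'+b$. Since $e'\ge0$ throughout, the claim follows. In particular, $\mathcal{N}_{0,0}$ is constant. If $\rho_\ell$ is unramified, its value at $x=0$ shows that its norm is $1$.

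Let $x=\alpha_\pi(\ell)t$. If $|t|=\ell^{-1/2+\vartheta/2}$, then $\|\mathcal{N}(x)\|\ll1$, by \eqref{eq:iso} and \eqref{eq:LRS}. If $|t|=\ell^{-1/2}$ and $\rho_\ell$ is unramified, then \eqref{eq:iso} and Cauchy's identity give
\[
\|\mathcal{N}(x)\|^2\le(1+O(1/\ell))\exp\Big(\sum_{a\ge1}\frac{|\mathsf{p}_a(x)-\overline{\mathsf{p}_a(\beta)}\ell^{-a/2}|^2}a\Big)\le1+O(\Xi_\ell).
\]
Here $\mathsf{p}_a$ is the $a$-th power sum, and
\[
\Xi_\ell=\frac1\ell+\sum_{a\ge1}\frac{|\mathsf{p}_a(\alpha_\pi(\ell))|^2+|\mathsf{p}_a(\beta)|^2}{a\ell^a}.
\]
Now let $|t|=\ell^{-\varepsilon}$. For a polynomial of degree $D$ and a radius $t_0\le|t|$, the squared norm at $t$ is at most $(D+1)(|t|/t_0)^{2D}$ times the mean square on the circle of radius $t_0$. Use $t_0=\ell^{-1/2}$ when $b=0$, and $t_0=\ell^{-1/2+\vartheta/2}$ when $b\ge1$. We obtain
\[
\sum_{e\ge1}\ell^{-e}\|\mathcal{N}_{e,0}(x)\|^2\ll\ell^{-\varepsilon}\Xi_\ell,\qquad\ell^{-e}\|\mathcal{N}_{e,b}(x)\|^2\ll(e+1)\ell^{nb-\vartheta e}.
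\]
The terms of $\sum_\ell\ell^{-\varepsilon}\Xi_\ell$ with large $a$ converge, by \eqref{eq:LRS}. The others are controlled by \eqref{eq:Li}. Together with \eqref{eq:supp}, this gives
\begin{equation}\label{eq:fin}
\prod_\ell\sum_{e,b}\ell^{-e}\|\mathcal{N}_{e,b}(x)\|^2\ll(Q\,\CC(\rho))^\varepsilon N_\rho^{n-\vartheta u}.
\end{equation}

\emph{Conclusion.} We have $M\ll N\le C^{u-1}$. By \eqref{eq:arch} and \eqref{eq:supp}, the $\rho$ with $\CC(\rho)>C$ therefore contribute negligibly to \eqref{eq:CT}. Here we use the trivial bound $Q^{O(1)}$ for \eqref{eq:CT} with $W_\infty$ replaced by its derivatives. For the other $\rho$, write
\[
\mathcal{R}\Pi(N)W=\frac1{2\pi i}\int\widehat\omega(z)N^zL^\circ(1+z,\pi\times\rho)\,\mathcal{R}W_\infty\otimes\bigotimes_\ell\mathcal{N}(\alpha_\pi(\ell)\ell^{-1/2-z})\,dz,
\]
and move the contour to $\Real z=-1/2+\varepsilon$. By the convexity bound, \eqref{eq:naive}, \eqref{eq:fin}, and the archimedean estimate, \eqref{eq:CT} is
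\[
\lesssim Q^{s/2}\int\CC(\rho)^{B-\vartheta u}\,d\nu(\rho).
\]
We have $s\le s_0\ll_n\log r$ and $u\ge r-2s_0$. So the integral is bounded when $r$ is large, by Lemma \ref{lem:nu}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sph}}

Put $\varepsilon_0=1/(1000s_0)$ and $\eta_s=C^{-1+2s\varepsilon_0}$. Then $\eta_s\le C^{-0.998}$ for $s\le s_0$. Let $I(r',s)$ be the supremum of
\[
\int_{[P_{r'}]}|f_{r'}|^2\,\theta_C\,\mathbf{1}_{\mu_s\le\eta_s}.
\]
We must bound $I(r,1)$. Let $r-s_0\le r'\le r$, and put $C_1=C^{0.995}$. If $\mu_{s_0}\le\eta_{s_0}$, then \eqref{eq:theta} gives $\theta_C\ll C^{-0.003s_0}\theta_{C_1}$. Lemma \ref{lem:crude} applies with $C_1$ in place of $C$, and it shows that $I(r',s_0)\ll C^{-1}$.

Let $s<s_0$. The lattices with $\mu_{s+1}\le\eta_{s+1}$ contribute at most $I(r',s+1)$ to $I(r',s)$. For any other lattice in the integral, let $V$ be the span of the vectors realizing the first $s$ minima. Then $\theta_C\ll\eta_s^s/\covol(\Lambda\cap V)$. There are three cases.

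If $\e_{r'}\in V$, then $f_{r'}$ is negligible, by Lemmas \ref{lem:torus} and \ref{lem:const}.

Suppose that $\e_{r'}\notin V$ and $\mu_1(\Lambda/(V+\Q\e_{r'}))\ge C^{\varepsilon_0}\eta_s$. Then $f_{r'}-c_Vf_{r'}$ is negligible, by Lemma \ref{lem:torus}. By Lemma \ref{lem:CT}, these lattices contribute
\[
\lesssim(Q^{1/2}C^{-0.998})^s\le C^{-0.27}.
\]

In the remaining case, $\Lambda/\Q\e_{r'}$ has $s+1$ independent vectors of length $\ll C^{\varepsilon_0}\eta_s=C^{-\varepsilon_0}\eta_{s+1}$. By descent, these lattices contribute $\ll I(r'-1,s+1)$.

Thus
\[
I(r',s)\ll I(r',s+1)+I(r'-1,s+1)+C^{-1/4}.
\]
Starting from $I(r,1)$, we reach $s=s_0$ in $s_0-1$ steps. This proves Proposition \ref{prop:sph}, and completes the proof of Theorem \ref{thm:main}. \qed

\section{Effective correlation and decorrelation}\label{sec:que}

We return to the notation of Theorem \ref{thm:que}. Let $F$ and $G$ be the unit vectors on $[\mathrm{PGL}_2]$, with its probability measure, that correspond to $f$ and $g$. For $b$ prime to $q$, a superscript $b$ denotes right translation by $\diag(1,b)$ at the primes dividing $b$.

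\begin{lem}\label{lem:que}
There is an absolute $\delta>0$ with the following property. Let $\Psi$ be a smooth function on $Y_0(b)$ that is constant outside a compact set, with derivatives of order $a$ bounded by $O_a(M^a)$. Then
\[
\int\Psi F^b\overline F=\int\Psi\int F^b\overline F+O\big((bM)^{O(1)}(kq)^{-\delta}\big).
\]
\end{lem}
\begin{proof}
Expand $\Psi$ spectrally. The constant function gives the main term. Write $\mathfrak{n}=N_{\ad f}\le q^2$, and let $\phi$ be an $L^2$-normalized cusp form in the expansion. Apply Ichino's formula \cite{Ich}. The local factors at $q$ and at infinity are bounded in \cite[Sections 2 and 3]{NPS}, and those at $b$ are polynomial in $b$. Since $L(1,\ad f)\gg(kq)^{-\varepsilon}$, we obtain
\[
\Big|\int\phi F^b\overline F\Big|^2\ll(b(1+|t_\phi|))^{O(1)}(kq)^{\varepsilon-1}\Big(\frac q{\sqrt{\mathfrak{n}}}\Big)^{7/32}|L(\tfrac12,\ad f\times\phi)|.
\]
By \cite{GeJ,KS}, the last factor is the central value for an isobaric sum of rank $6$. Its conductor is $\ll(k^2\mathfrak{n})^2\CC(\phi)^3$. By Theorem \ref{thm:main}, there is a small $\delta'>0$ such that the right side is
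\[
\ll(b(1+|t_\phi|))^{O(1)}(kq)^\varepsilon(k^2\mathfrak{n})^{-\delta'}\Big(\frac q{\sqrt{\mathfrak{n}}}\Big)^{-25/32}\ll(b(1+|t_\phi|))^{O(1)}(kq)^{-\delta'}.
\]
For Eisenstein series, Rankin--Selberg unfolding gives the same estimate. There the central value is replaced by $|L(\frac12+it,\ad f\otimes\chi)|^2$, with $\chi$ a character modulo $b$. Summing over the spectrum costs a fixed Sobolev norm of $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:que}]
If $f=g$, take $b=1$ in Lemma \ref{lem:que}.

Let $f\ne g$. Since $F$ and $G$ are orthogonal, we may subtract from $\varphi$ its mean. Then $\int\varphi^b\overline\varphi\ll b^{-1/2+7/64+\varepsilon}$ by the Kim--Sarnak bound, and $\int F^b\overline F\ll b^{-1/2+\varepsilon}$ by Deligne's bound. Apply Lemma \ref{lem:que} with $\Psi=\varphi^b\overline\varphi$. For the unitarily normalized Hecke operators, we get
\[
\langle T_b(\varphi F),\varphi F\rangle\ll b^{-1/3}+(bM)^{O(1)}(kq)^{-\delta}.
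\]
Let $L$ be a small fixed power of $kq$, and let $\mathcal{P}$ be the set of primes $\ell\nmid q$ in $[L,2L]$. Since $\lambda_g(\ell)^2-\lambda_g(\ell^2)=1$, each $\ell\in\mathcal{P}$ has a power $b_\ell\in\{\ell,\ell^2\}$ with $|\lambda_g(b_\ell)|\ge1/2$. Put $\mathcal{T}=\sum_{\ell\in\mathcal{P}}\operatorname{sgn}(\lambda_g(b_\ell))T_{b_\ell}$. By the Hecke relations,
\[
|\langle\varphi F,G\rangle|^2\ll\frac{\|\mathcal{T}(\varphi F)\|^2}{|\mathcal{P}|^2}\ll\frac1{|\mathcal{P}|}+L^{-2/3}+(LM)^{O(1)}(kq)^{-\delta}.
\]
The theorem follows, with a smaller value of $\delta$.
\end{proof}

\end{document}
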